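\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newtheorem{define}{Definition}[section]
\newtheorem{hypothesis}{Hypothesis}[section]
\newcommand{\nrm}[1]{\lVert #1\rVert}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\bt}{\bar{\theta}}
\newcommand{\bR}{\bar{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fq}{\mathfrak{q}}
\allowdisplaybreaks

\begin{document}
\title[Non-uniqueness in law from every initial data]{Non-uniqueness in law from every initial data for Leray--Hopf solutions of the surface quasi-geostrophic equations forced by rough noise}
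\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional surface quasi-geostrophic equations with dissipation of small fractional order, forced by additive Gaussian noise. The noise is white in time. It may be non-degenerate, spatially homogeneous, arbitrarily small, and H\"older continuous in space of any order below one. We prove that Leray--Hopf solutions, for which the Hamiltonian obeys the path-wise energy inequality, are non-unique in law for \emph{every} initial data of finite energy, including zero. We also prove that stationary Leray--Hopf solutions are not unique. The proof shows that the noise imposes a large strain on the flow, from which a small Reynolds stress extracts the energy needed for convex integration.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation from physics and mathematics}
The two-dimensional (2-d) surface quasi-geostrophic (QG) equations govern the temperature on the boundary of a rapidly rotating, stratified fluid. Since \cite{CMT94} they have also served as a model for the three-dimensional (3-d) Euler and Navier--Stokes (NS) equations. In statistical theories of turbulence, such equations are driven by a random force, and one speaks of \emph{the} law of the flow and of \emph{the} stationary state. This presumes that the equation, the energy inequality, and the statistics of the force determine them. It has long been hoped that non-degenerate additive noise would make this true even where the deterministic theory is incomplete (see \cite{DD03, FR08}). In this manuscript we show that such noise can have the opposite effect, and that it can do so for all initial data at once.

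\subsection{Previous works}
Let $\T^{2} \triangleq (\mathbb{R}/2\pi\mathbb{Z})^{2}$, $\Lambda \triangleq (-\Delta)^{\frac12}$, and $x^{\bot} \triangleq (-x_{2}, x_{1})$. For a mean-zero temperature $\theta$ we study
\begin{equation}\label{QG}
d\theta + [u\cdot\nabla\theta + \Lambda^{\gamma}\theta]\,dt = G\,dW, \qquad u = \nabla^{\bot}\Lambda^{-1}\theta,
\end{equation}
where $\gamma > 0$ and $W$ is a cylindrical Wiener process on a separable Hilbert space $U$. We abbreviate the norm of $\dot{H}^{s}(\T^{2})$ by $\nrm{\cdot}_{s}$. By \emph{energy} we mean the Hamiltonian $\nrm{\theta}_{-1/2}^{2}$. It equals $\nrm{v}_{1/2}^{2}$ for the momentum $v = \nabla^{\bot}\Lambda^{-2}\theta$ of \cite{BSV19, Y22}. We set
\begin{equation*}
(f,g) \triangleq \langle \Lambda^{-1}f, g\rangle_{L^{2}}, \qquad \iota \triangleq \tfrac{\gamma-1}{2}, \qquad \fq \triangleq \nrm{G}_{L_{2}(U,\dot{H}^{-1/2})}^{2},
\end{equation*}
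where $L_{2}$ denotes the Hilbert--Schmidt class, and define the \emph{energy defect}
\begin{equation}\label{defect}
\cD(t) \triangleq \nrm{\theta(0)}_{-1/2}^{2} + 2\int_{0}^{t}(\theta, G\,dW) + \fq t - \nrm{\theta(t)}_{-1/2}^{2} - 2\int_{0}^{t}\nrm{\theta}_{\iota}^{2}\,ds.
\end{equation}
It vanishes for smooth solutions. A Leray--Hopf solution is a weak solution whose defect does not decrease (see Definition \ref{def LH}).

For $G = 0$, global weak solutions were found by Resnick \cite{R95} in $L^{2}$ and by Marchand \cite{M08} in $\dot{H}^{-1/2}$. Buckmaster, Shkoller, and Vicol \cite{BSV19} proved non-uniqueness of weak solutions by convex integration, and \cite{CKL21, IM21} gave other schemes. The Onsager threshold for the inviscid equations was reached in \cite{DGR24, IL24}, and solutions with integrable temperature were constructed in \cite{BJN26, HL26}.

In the stochastic case, R\"ockner, Zhu, and Zhu \cite{RZZ15} obtained martingale solutions and, for $\gamma > 1$ and suitable noise, path-wise uniqueness and unique ergodicity. Adapting the strategy of Hofmanov\'a, Zhu, and Zhu \cite{HZZ19}, Yamazaki \cite{Y22} proved non-uniqueness in law of \eqref{QG} for $\gamma < \frac32$; that work is our starting point. Its solutions start from data produced by the construction, and they are told apart from Galerkin limits precisely by violating the energy inequality. Non-uniqueness from prescribed data and non-unique stationary solutions were obtained in \cite{HZZ22, HLZZ23} for very irregular noise, again without an energy inequality. Rough noise of transport type, in contrast, can restore uniqueness for active scalars \cite{BGM24, GLP26}.

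Non-uniqueness in the presence of an energy inequality has been proved in two ways. The first uses convex integration and gives special initial data, called wild, for the Euler equations \cite{DS10, S11, SW12, DaS17} and for the NS equations with dissipation of small order \cite{CDD18, D19}. The second uses an unstable flow. It applies to the forced NS equations \cite{ABC22}, the forced QG equations \cite{CFMS25, MS26}, and the unforced NS equations with particular singular data \cite{HWY25, HQSZ26}. It also gives non-uniqueness in law for the stochastic NS equations with an additional, specially designed force \cite{BJLZ23, HZZ24}. In all of these works the data or the force is of a special form. Concerning stationary states, each Markov selection of the 3-d NS equations with suitable non-degenerate noise has a unique invariant measure. These measures are mutually equivalent, but whether they coincide was left open \cite{DD03, R08}.

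\section{Statement of main results and new ideas}

\subsection{Statement of main results}
Let $P_{K}$ be the projection onto the Fourier modes $\lvert k\rvert \leq K$. We assume that $G$ takes values in mean-zero functions and that, for some $\kappa \in (0,1)$,
\begin{equation}\label{noise}
G \in L_{2}(U, L^{2}), \qquad G: U \to \dot{H}^{1} \text{ is bounded}, \qquad \liminf_{K\to\infty} K^{-2\kappa}\nrm{P_{K}G}_{L_{2}(U,\dot{H}^{1})}^{2} > 0.
\end{equation}
The model case is $G = \epsilon\Lambda^{-1-\alpha}$ on mean-zero $L^{2}$, with any $\epsilon > 0$ and $\alpha \in (0,1)$. Then $\kappa = 1-\alpha$, and $GW(t)$ is a homogeneous Gaussian field that is H\"older continuous of every order below $\alpha$.

\begin{theorem}\label{thm 1}
Suppose that \eqref{noise} holds and $0 < \gamma \leq 10^{-9}\kappa$. Then for every $\theta^{\mathrm{in}} \in \dot{H}^{-1/2}(\T^{2})$ there exist two Leray--Hopf solutions of \eqref{QG} on $[0,\infty)$ starting from $\theta^{\mathrm{in}}$ whose laws differ on $[0,T]$ for every $T > 0$. Almost surely (a.s.), both satisfy $\cD(t) > 0$ for all $t > 0$.
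\end{theorem}

\begin{theorem}\label{thm 2}
Under the same hypotheses there exist two stationary Leray--Hopf solutions $\theta^{1}, \theta^{2}$ of \eqref{QG} such that
\begin{equation*}
2\,\E\nrm{\theta^{2}(0)}_{\iota}^{2} < \fq = 2\,\E\nrm{\theta^{1}(0)}_{\iota}^{2}.
\end{equation*}
In particular, their one-time marginals are different.
\end{theorem}

\noindent Convex combinations give a continuum of laws in both theorems. To the best of our knowledge, these are the first results on an incompressible fluid with Gaussian forcing in which solutions obeying the energy inequality are non-unique for all initial data.

\begin{remark}\rm
The non-uniqueness is caused by the noise: if $G = 0$ and $\theta^{\mathrm{in}} = 0$, then the energy inequality forces $\theta \equiv 0$. In the model case the noise becomes Lipschitz for $\alpha > 1$. There one expects weak--strong uniqueness for smooth data up to a stopping time, so that the range $\alpha < 1$ should be optimal. We neither prove nor use this.

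Three limitations should be noted. First, $\gamma$ is small. We have not optimized the constant $10^{-9}$; scaling suggests that the true range is $\gamma < \frac23\kappa$. Second, our solutions are probabilistically weak, as are the usual Galerkin limits. Third, the energy is the Hamiltonian, as in \cite{M08, Y22}, and we make no claim about Resnick's class $L_{t}^{\infty}L_{x}^{2}$.
\end{remark}

\subsection{Difficulties and new ideas to overcome them}
There are three obstacles.
\begin{enumerate}[label=(\Alph*)]
\item Convex integration adds oscillations, and oscillations carry energy. If both the initial data and the energy inequality are prescribed, then no energy is available for them.
\item The background flow is an arbitrary solution of a super-critical equation with data in $\dot{H}^{-1/2}$. We know nothing of its shape, so we cannot look for an unstable mode.
\item The oscillations are damped by $\Lambda^{\gamma}$ and interact with the stochastic integral in \eqref{defect}. Both effects must be accounted for at all times.
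\end{enumerate}
We handle them as follows.
\begin{enumerate}[label=(\Alph*)]
\item We apply to the background a feedback stress of size $t^{A}$ that opposes its strain, and collect the work done in a reservoir $e(t)$. Oscillations with energy of order $t^{A}$ suffice to realize this stress. If the strain exceeds $t^{-2}$ on average, then $e(t) \gtrsim t^{A-1}$, so that the stress pays for itself.
\item The noise forces such a strain on \emph{every} background. We apply It\^o's formula to $\log(1+X)$, where $X$ is a truncated square of the $\dot{H}^{1}$-norm. The It\^o correction is large unless $X$ is large, and only a large strain can offset it. An eddy viscosity proportional to $e(t)$ then yields $\nrm{\bt(t)}_{L^{2}} \leq t^{-1}$ for the background $\bt$. No further spatial regularity is needed.
\item We let the reservoir leak at the rate $e(t)/t$, which covers the dissipation when $\gamma$ is small. The stochastic integral is included, after an integration by parts, in the quantity that the iteration prescribes.
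\end{enumerate}

Several ingredients are borrowed. That a subsolution can draw energy from a rough flow goes back to the vortex sheet of Sz\'ekelyhidi \cite{S11}; our stress resembles the eddy viscosities of Smagorinsky and Ladyzhenskaya. The waves with frequencies on one circle come from \cite{BSV19}, and the formulation for the scalar follows \cite{CKL21, IM21}. Switching on the steps of the iteration one by one near $t = 0$ is taken from \cite{DaS17}. Paying for weak dissipation with a steep energy profile is taken from \cite{CDD18}, and one-sided mollification in time from \cite{HZZ19, Y22}.

Section \ref{sec 3} collects notations and three lemmas. Section \ref{sec 4} proves the theorems, leaving a compactness argument to the Appendix.

\section{Preliminaries}\label{sec 3}

\subsection{Notations and assumptions}
We write $a \lesssim b$ if $a \leq Cb$. The measure on $\T^{2}$ has total mass one, $\langle\cdot,\cdot\rangle$ is the $L^{2}$-inner product, and $f = \sum_{k}\hat{f}(k)e^{ik\cdot x}$. Temperatures are mean-zero. Stresses and amplitudes need not be, and for them we use the inhomogeneous spaces $H^{s}$. We denote by $E_{n}$ the space of real mean-zero $f$ with $P_{n}f = f$. For $m \in \{0,1\}$ we use the algebra norms
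\begin{equation*}
\nrm{f}_{\cA^{m}} \triangleq \sum_{k}(1+\lvert k\rvert)^{m}\lvert\hat{f}(k)\rvert \lesssim \nrm{f}_{C^{m+2}}.
\end{equation*}
The Littlewood--Paley blocks $\Delta_{j}$, $j \geq 0$, have smooth non-negative radial symbols supported in $\{2^{j-1} < \lvert k\rvert < 2^{j+1}\}$. They sum to the identity on mean-zero functions.

We identify a symmetric trace-free stress with a vector $R \in \mathbb{R}^{2}$ and define
\begin{equation*}
D \triangleq (\partial_{1}^{2} - \partial_{2}^{2},\ 2\partial_{1}\partial_{2}), \qquad \cB f \triangleq \Lambda^{-4}Df.
\end{equation*}
Because $D\cdot D = \Lambda^{4}$, we have $D\cdot\cB f = f$ and $\nrm{\cB f}_{L^{2}} = \nrm{f}_{-2}$ for mean-zero $f$.

\subsection{Convex integration}
Let $N(f,g) \triangleq \frac12(\nabla^{\bot}\Lambda^{-1}f\cdot\nabla g + \nabla^{\bot}\Lambda^{-1}g\cdot\nabla f)$. Then $N(e^{ik\cdot x}, e^{il\cdot x}) = \mathfrak{n}(k,l)e^{ir\cdot x}$, where $r = k+l$ and
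\begin{equation}\label{symbol}
\mathfrak{n}(k,l) = -\frac{k^{\bot}\cdot l}{2}\Big(\frac{1}{\lvert k\rvert} - \frac{1}{\lvert l\rvert}\Big) = \frac{(k^{\bot}\cdot r)\,((k-l)\cdot r)}{2\lvert k\rvert\lvert l\rvert(\lvert k\rvert + \lvert l\rvert)}.
\end{equation}

\begin{lemma}\label{lem N}
For mean-zero $f$ and $g$,
\begin{subequations}
\begin{align}
&\nrm{N(f,g)}_{-4} \lesssim \nrm{f}_{-1/2}\nrm{g}_{-1/2}, \label{N1}\\
&\nrm{\cB N(f,g)}_{L^{2}} \leq \min\{\nrm{\Lambda^{-1}f}_{\cA^{0}}\nrm{g}_{L^{2}},\ \nrm{f}_{\cA^{0}}\nrm{g}_{-1}\}, \label{N2}\\
&\nrm{\cB N(f,g)}_{1} \leq \nrm{f}_{\cA^{0}}\nrm{g}_{L^{2}}. \label{N3}
\end{align}
\end{subequations}
\end{lemma}

\begin{proof}
We have $\lvert k^{\bot}\cdot l\rvert \leq \lvert r\rvert\min\{\lvert k\rvert,\lvert l\rvert\}$ and $\big\lvert\lvert k\rvert - \lvert l\rvert\big\rvert \leq \lvert r\rvert$. Hence $\lvert\mathfrak{n}(k,l)\rvert \leq \lvert r\rvert^{2}/(2\max\{\lvert k\rvert,\lvert l\rvert\})$. Now \eqref{N1} follows from the Cauchy--Schwarz inequality and $\sum_{r\neq0}\lvert r\rvert^{-4} < \infty$. The other bounds follow from Young's inequality for convolutions and $\lvert r\rvert \leq 2\max\{\lvert k\rvert,\lvert l\rvert\}$.
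\end{proof}

By \eqref{N1}, $u\cdot\nabla\theta = N(\theta,\theta)$ extends continuously to $\theta \in \dot{H}^{-1/2}$. This extension is the usual one given by Calder\'on's commutator \cite{M08, BSV19}. Next, we define
\begin{equation*}
\zeta_{1} \triangleq (1,0), \quad \zeta_{2} \triangleq (0,1), \quad \zeta_{3} \triangleq (\tfrac35,\tfrac45), \quad \zeta_{4} \triangleq (-\tfrac45,\tfrac35),
\end{equation*}
as well as $\sigma_{1} = -\sigma_{2} \triangleq (0,1)$ and $\sigma_{4} = -\sigma_{3} \triangleq (\frac{24}{25},\frac{7}{25})$. The following lemma is a direct computation.

\begin{lemma}\label{lem geo}
We have $D\cdot(f\sigma_{j}) = 2(\zeta_{j}^{\bot}\cdot\nabla)(\zeta_{j}\cdot\nabla)f$. The linear forms
\begin{equation*}
\ell_{1}(R) = -\ell_{2}(R) \triangleq 2R_{2} - \tfrac{7}{12}R_{1}, \qquad \ell_{4}(R) = -\ell_{3}(R) \triangleq \tfrac{25}{12}R_{1}
\end{equation*}
satisfy $\lvert\ell_{j}(R)\rvert \leq \frac{25}{12}\lvert R\rvert$ and $\sum_{j=1}^{4}(g + \ell_{j}(R))\sigma_{j} = 4R$ for all $g \in \mathbb{R}$ and $R \in \mathbb{R}^{2}$.
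\end{lemma}

\begin{lemma}\label{lem wave}
For $\lambda \in 5\mathbb{N}$ and real functions $a = (a_{1},\dots,a_{4})$ in $\cA^{1}$, let
\begin{equation*}
w[a] \triangleq \sqrt{2\lambda}\sum_{j=1}^{4}(P_{\lambda/20}a_{j})\cos(\lambda\zeta_{j}\cdot x).
\end{equation*}
Its frequencies lie in $\{\frac{\lambda}{2} \leq \lvert k\rvert \leq 2\lambda\}$, and
\begin{subequations}
\begin{align}
&\Big\lvert\nrm{w[a]}_{-1/2}^{2} - \sum_{j}\nrm{a_{j}}_{L^{2}}^{2}\Big\rvert \lesssim \lambda^{-1}\nrm{a}_{\cA^{1}}^{2}, \label{wave energy}\\
&N(w[a],w[a]) = D\cdot\Big(-\frac14\sum_{j}a_{j}^{2}\sigma_{j} + Q(a,a)\Big), \label{wave stress}
\end{align}
\end{subequations}
where $Q$ is bilinear and $\lambda\nrm{Q(a,a')}_{\cA^{0}} + \nrm{Q(a,a')}_{\cA^{1}} \lesssim \nrm{a}_{\cA^{1}}\nrm{a'}_{\cA^{1}}$.
\end{lemma}

\begin{proof}
Let $\tilde{a}_{j} \triangleq P_{\lambda/20}a_{j}$, so that $\nrm{a_{j} - \tilde{a}_{j}}_{\cA^{0}} \lesssim \lambda^{-1}\nrm{a_{j}}_{\cA^{1}}$. For $\lvert p\rvert \leq \lambda/20$, the Fourier coefficient of $w[a]$ at $\pm\lambda\zeta_{j} + p$ is $\sqrt{\lambda/2}\,\hat{a}_{j}(p)$. The eight points $\pm\zeta_{j}$ are at least $\frac12$ apart. Together with $\lambda/\lvert\pm\lambda\zeta_{j} + p\rvert = 1 + O(\lvert p\rvert/\lambda)$, this gives \eqref{wave energy}.

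The identity \eqref{wave stress} holds with
\begin{equation*}
Q(a,a') \triangleq \frac14\sum_{j}(a_{j}a_{j}' - \tilde{a}_{j}\tilde{a}_{j}')\sigma_{j} + \cB\Big[N(w[a],w[a']) + \frac14 D\cdot\sum_{j}\tilde{a}_{j}\tilde{a}_{j}'\sigma_{j}\Big].
\end{equation*}
The first sum obeys the claimed bounds. The second term has frequencies of size at most $3\lambda$, so it suffices to bound it in $\cA^{0}$. Consider $k = \lambda\zeta + p$ and $l = \lambda\zeta' + p'$ with $\zeta,\zeta' \in \{\pm\zeta_{j}\}$.

If $\zeta + \zeta' \neq 0$, then $\lvert r\rvert \gtrsim \lambda$, while the first formula in \eqref{symbol} gives $\lvert\mathfrak{n}(k,l)\rvert \leq \frac12\big\lvert\lvert k\rvert - \lvert l\rvert\big\rvert \leq \lvert p\rvert + \lvert p'\rvert$. If $\zeta + \zeta' = 0$, then the second formula gives
\begin{equation*}
\mathfrak{n}(k,l) = \frac{(\zeta^{\bot}\cdot r)(\zeta\cdot r)}{2\lambda} + O\Big(\frac{\lvert r\rvert^{2}(\lvert p\rvert + \lvert p'\rvert)}{\lambda^{2}}\Big).
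\end{equation*}
The leading terms sum to $-\frac12\sum_{j}(\zeta_{j}^{\bot}\cdot\nabla)(\zeta_{j}\cdot\nabla)(\tilde{a}_{j}\tilde{a}_{j}')$, which cancels inside the bracket by Lemma \ref{lem geo}. In both cases the remaining symbol is $O(\lvert r\rvert^{2}\lambda^{-2}(\lvert p\rvert + \lvert p'\rvert))$. The operator $\cB$ contributes $\lvert r\rvert^{-2}$ and the two waves contribute $\lambda$, so the bound follows.
\end{proof}

\section{Proofs of Theorems \ref{thm 1}--\ref{thm 2}}\label{sec 4}

\begin{define}\label{def LH}\rm
A \emph{Leray--Hopf solution} of \eqref{QG} consists of a filtered probability space, a cylindrical Wiener process $W$ on it, and an adapted process $\theta$ such that a.s.
\begin{enumerate}
\item[(M1)] $\theta$ is weakly continuous in $\dot{H}^{-1/2}$ and belongs to $L_{\mathrm{loc}}^{2}([0,\infty);\dot{H}^{\iota})$;
\item[(M2)] $\theta(t) = \theta(0) - \int_{0}^{t}[N(\theta,\theta) + \Lambda^{\gamma}\theta]\,ds + GW(t)$ for all $t \geq 0$;
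\item[(M3)] $\cD(t) \geq \cD(s)$ for $s = 0$ and almost every (a.e.) $s > 0$, and for all $t \geq s$.
\end{enumerate}
It is \emph{stationary} if the law of $(\theta(h+\cdot), W(h+\cdot) - W(h))$ does not depend on $h \geq 0$.
\end{define}

\begin{define}\rm
Let $n \in \mathbb{N}$ and $\epsilon \in [0,1]$. Let $\cD_{n}$ be given by \eqref{defect} with $G$ replaced by $P_{n}G$, also in the definition of $\fq$. An \emph{$(n,\epsilon)$-approximation} is an adapted process $\theta$, with paths that are c\`adl\`ag in $\dot{H}^{-1/2}$ and belong to $L_{\mathrm{loc}}^{2}([0,\infty);\dot{H}^{\iota})$, such that (M2) holds after applying $P_{n}$ to both sides and
\begin{equation}\label{approx energy}
\cD_{n}(t) - \cD_{n}(s) \geq -\epsilon(2+t-s) \quad \text{for all } 0 \leq s \leq t.
\end{equation}
\end{define}

The Galerkin approximation in $E_{n}$ is an $(n,0)$-approximation with $\cD_{n} \equiv 0$. The next result is proved in the Appendix.

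\begin{proposition}\label{prop compact}
Let $\theta^{n}$ be $(n,\epsilon_{n})$-approximations driven by $W^{n}$, with $\epsilon_{n} \to 0$ and $\sup_{n}\E\nrm{\theta^{n}(0)}_{-1/2}^{2} < \infty$. Then for every $T > 0$,
\begin{equation}\label{moment}
\sup_{n}\E\Big[\sup_{t\leq T}\nrm{\theta^{n}(t)}_{-1/2}^{2} + \int_{0}^{T}\nrm{\theta^{n}}_{\iota}^{2}\,dt\Big] < \infty.
\end{equation}
Every subsequence has a further subsequence along which $(\theta^{n}, P_{n}\theta^{n}, W^{n})$ converges in law to some $(\theta,\theta,W)$. The first component converges in $L_{\mathrm{loc}}^{2}([0,\infty);\dot{H}^{-1/2})$ and the second in $C([0,\infty);\dot{H}^{-4})$. The limit satisfies (M1), (M2), and (M3) for a.e.\ $s$.

If $\theta^{n}(0) = P_{n}\theta^{\mathrm{in}}$, then the limit is a Leray--Hopf solution starting from $\theta^{\mathrm{in}}$, and for all $t, d > 0$,
\begin{equation}\label{defect limit}
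\Prob\Big(\inf_{t'\geq t}\cD(t') \geq d\Big) \geq \liminf_{n\to\infty}\Prob\Big(\inf_{t'\geq t}\cD_{n}(t') \geq d - \epsilon_{n}\Big).
\end{equation}
\end{proposition}

We now define the background flow. We fix
\begin{equation}\label{parameters}
B \triangleq \lceil 7/\kappa\rceil, \qquad p \triangleq 2B, \qquad A \triangleq 25B \leq 200/\kappa,
\end{equation}
so that $10^{6}A\gamma \leq \frac12$. We take a smooth $\phi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and set $S_{t} \triangleq \phi(t^{5B}\Lambda)$. The smoothed strain of $f$ and the stress aligned with it are
\begin{equation*}
Y_{t}(f) \triangleq S_{t}D\Lambda^{-1}f, \qquad \Phi_{t}(f) \triangleq S_{t}F(Y_{t}(f)), \qquad F(Y) \triangleq \frac{\lvert Y\rvert^{p-2}Y}{(1+\nrm{Y}_{L^{p}}^{p})^{(p-1)/p}}.
\end{equation*}
For $n \in \mathbb{N}$ we put
\begin{equation*}
Z \triangleq P_{n}GW, \qquad \pi_{n}(t) \triangleq t^{A-2}1_{\{t\leq 2n^{-1/B}\}}, \qquad \epsilon_{n} \triangleq \int_{0}^{1}\pi_{n}\,dt,
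\end{equation*}
so that $\epsilon_{n} \to 0$. With a constant $\eta > 0$ to be chosen, we consider the following system for $(\bt,e) \in E_{n}\times\mathbb{R}$ on $[0,1]$:
\begin{subequations}\label{system}
\begin{align}
&d\bt + [P_{n}N(\bt,\bt) + \Lambda^{\gamma}\bt]\,dt = P_{n}D\cdot\bR\,dt + dZ, \label{system a}\\
&\bR \triangleq -\nu\cB\Lambda\bt - t^{A}\Phi_{t}(\bt), \qquad \nu \triangleq t^{A} + \eta e, \label{system b}\\
&e(t) = \frac1t\int_{0}^{t}s(\Pi + \pi_{n})\,ds, \qquad \Pi \triangleq -2(\bt, D\cdot\bR). \label{system c}
\end{align}
\end{subequations}
The small credit $\pi_{n}$ is needed because $Z$ is not rough beyond the frequency $n$. Since $D$ and $S_{t}$ are symmetric, and $y^{p}(1+y^{p})^{(1-p)/p} \geq (y-1)_{+}$ for $y \geq 0$,
\begin{equation}\label{production}
\Pi \geq 2\nu\nrm{\bt}_{L^{2}}^{2} + 2t^{A}\big(\nrm{Y_{t}(\bt)}_{L^{p}} - 1\big)_{+}.
\end{equation}
The coefficients of \eqref{system} are locally Lipschitz and the kernel $s/t$ is bounded. Hence Picard iteration gives a unique local adapted solution. It has $e(0) = 0$, and $e, \Pi \geq 0$ by \eqref{production} and Gr\"onwall's inequality. By It\^o's formula the defect of $\bt$ is $\int_{0}^{t}\Pi\,ds$, which rules out explosion. Moreover,
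\begin{equation}\label{reservoir}
e' = \Pi + \pi_{n} - \frac{e}{t}, \qquad t\mapsto te(t) \text{ is non-decreasing}.
\end{equation}

The following proposition is the heart of the proof.

\begin{proposition}\label{prop base}
Let $L \geq 1$, $L' \triangleq L + \fq + 2$, and $\eta \triangleq (200\sqrt{L'})^{-1}$. There exist $c, C > 0$ and an arbitrarily small $T_{0} \in (0,1)$, all independent of $n$, with the following property. For every $\mathcal{F}_{0}$-measurable $\bt(0) \in E_{n}$ with $\nrm{\bt(0)}_{-1/2}^{2} \leq L$, there is a stopping time $\ft \in (0,T_{0}]$ such that
\begin{equation}\label{stopping}
\Prob(\ft \leq t \mid \mathcal{F}_{0}) \leq Ct^{A} \quad \text{for all } t < T_{0},
\end{equation}
and, for all $0 < s \leq t \leq \ft$,
\begin{equation}\label{key}
e(t) \geq ct^{A-1} \geq 2t^{A}, \qquad \nrm{\bR(t)}_{L^{1}} \leq \frac{e(t)}{100}, \qquad \nrm{\bt(t)}_{-1/2}^{2} + e(t) \leq L',
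\end{equation}
as well as
\begin{subequations}\label{poly}
\begin{align}
&\nrm{\bt(t)}_{L^{2}} + \nrm{\bR(t)}_{H^{1}} + e(t) \leq t^{-3}, \qquad \nrm{Z(t) - Z(s)}_{L^{2}} \leq (t-s)^{\frac14}, \label{poly a}\\
&\nrm{\bt(t) - \bt(s)}_{-1} + \nrm{\bR(t) - \bR(s)}_{L^{2}} + \lvert e(t) - e(s)\rvert \leq s^{-3}(t-s)^{\frac{1}{16}}. \label{poly b}
\end{align}
\end{subequations}
\end{proposition}

The convex integration is deterministic. For $f$ such that $P_{n}f$ is $C^{1}$ in time, we write
\begin{equation*}
\cI[f](t) \triangleq (Z(t), f(t)) - \int_{0}^{t}(Z, \partial_{s}P_{n}f)\,ds.
\end{equation*}
If $f$ is adapted and $Z = P_{n}GW$, then this is the It\^o integral $\int_{0}^{t}(f, dZ)$.

\begin{proposition}\label{prop CI}
There exists $T_{*} = T_{*}(A) > 0$ with the following property. Let $n \in \mathbb{N}$ and $\tau \leq T_{*}$. Let $\bt, Z: [0,\tau] \to E_{n}$ and $e: [0,\tau] \to \mathbb{R}$ be continuous, with $Z(0) = 0$ and $e(0) = 0$. Suppose that these functions and a stress $\bR$ satisfy \eqref{poly} on $(0,\tau]$, and that
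\begin{equation}\label{strict}
e(t) \geq t^{A}, \qquad \nrm{\bR(t)}_{L^{1}} \leq \frac{e(t)}{50}.
\end{equation}
Then there exists $w \in C([0,\tau];\dot{H}^{-1/2})$, with $w(0) = 0$ and $P_{n}w$ of class $C^{1}$, such that
\begin{subequations}
\begin{align}
&\partial_{t}w + \Lambda^{\gamma}w + 2N(\bt,w) + N(w,w) = -D\cdot\bR, \label{CI a}\\
&\nrm{w}_{-1/2}^{2} + 2(\bt,w) - 2\cI[w] = e, \qquad \lvert\cI[w](t)\rvert \leq t^{A}, \label{CI b}\\
&2\nrm{w}_{\iota}^{2} + 4\lvert(\Lambda^{\gamma}\bt, w)\rvert \leq \frac{e}{2t}. \label{CI c}
\end{align}
\end{subequations}
Moreover, $w(t)$ is a measurable function of the restriction of $(\bt, Z, \bR, e)$ to $[0,t]$, and it does not depend on $\tau$.
\end{proposition}

Combining these two results gives our approximations.

\begin{proposition}\label{prop glue}
In the setting of Proposition \ref{prop base}, let $T_{0} \leq T_{*}$. For each $\vartheta \in \{\frac12, 1\}$ there exists an $(n,\epsilon_{n})$-approximation $\theta^{\vartheta}$ that starts from $\bt(0)$ and takes values in $E_{n}$ for $t \geq \ft$. Its defect satisfies $\cD_{n}(t) - \cD_{n}(s) \geq -\epsilon_{n}$ for all $s \leq t$. On $\{\ft > t\}$,
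\begin{subequations}
\begin{align}
&\Big\lvert\nrm{\theta^{\vartheta}(t)}_{-1/2}^{2} - \nrm{\bt(t)}_{-1/2}^{2} - \vartheta e(t)\Big\rvert \leq 2t^{A}, \label{glue a}\\
&\inf_{t'\geq t}\cD_{n}(t') \geq \frac{c}{4A}t^{A-1} - \epsilon_{n}. \label{glue b}
\end{align}
\end{subequations}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop glue} assuming Propositions \ref{prop base}--\ref{prop CI}]
By \eqref{key}, we may apply Proposition \ref{prop CI} to $(\bt, Z, \bR, \vartheta e)$ with $\tau = \ft$ and obtain an adapted $w$. We let $\theta^{\vartheta} \triangleq \bt + w$ on $[0,\ft)$. On $[\ft,\infty)$ we let $\theta^{\vartheta}$ be the Galerkin approximation starting from $P_{n}(\bt + w)(\ft)$. The projected equation holds by \eqref{system a} and \eqref{CI a}, and \eqref{glue a} follows from \eqref{CI b}.

For $t < \ft$, we expand the squares in \eqref{defect} and use \eqref{CI b} to get
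\begin{equation*}
\cD_{n}(t) = \int_{0}^{t}\Pi\,ds - \vartheta e(t) - \int_{0}^{t}\big[2\nrm{w}_{\iota}^{2} + 4(\Lambda^{\gamma}\bt, w)\big]\,ds.
\end{equation*}
The last integral converges by \eqref{CI c}, because $e/t$ is integrable by \eqref{reservoir}. The same two relations give
\begin{equation*}
\cD_{n}' \geq (1-\vartheta)\Pi + \frac{\vartheta e}{2t} - \pi_{n} \geq \frac{c}{4}t^{A-2} - \pi_{n}.
\end{equation*}
At time $\ft$ the projection can only increase $\cD_{n}$, and afterwards $\cD_{n}$ is constant. The remaining claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm 1}]
We take $L \triangleq 1 + \nrm{\theta^{\mathrm{in}}}_{-1/2}^{2}$ and $\bt(0) \triangleq P_{n}\theta^{\mathrm{in}}$. We denote the processes of Proposition \ref{prop glue} by $\theta^{\vartheta,n}$. For fixed $n$, both are built from the same $(\bt, e, \ft)$. The functional
\begin{equation*}
\mathcal{H}_{T}(\theta) \triangleq \frac1T\int_{T}^{2T}\min\{\nrm{\theta(t)}_{-1/2}^{2},\ L'+2\}\,dt
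\end{equation*}
is bounded and continuous on $L^{2}(0,2T;\dot{H}^{-1/2})$. On $\{\ft > 2T\}$ the truncation is inactive by \eqref{key} and \eqref{glue a}, and
\begin{equation*}
\mathcal{H}_{T}(\theta^{1,n}) - \mathcal{H}_{T}(\theta^{1/2,n}) \geq \frac{c}{2}T^{A-1} - 4(2T)^{A}.
\end{equation*}
The complement has probability $O(T^{A})$ by \eqref{stopping}. Hence, for all sufficiently small $T$ and all $n$,
\begin{equation*}
\E\mathcal{H}_{T}(\theta^{1,n}) - \E\mathcal{H}_{T}(\theta^{1/2,n}) \geq \frac{c}{4}T^{A-1}.
\end{equation*}
By Proposition \ref{prop compact}, both sequences converge along a common subsequence to Leray--Hopf solutions starting from $\theta^{\mathrm{in}}$. The last inequality passes to the limit, so the two laws differ on $[0,2T]$ for all small $T$.

Finally, by \eqref{defect limit}, \eqref{stopping}, and \eqref{glue b}, each limit has $\cD > 0$ on $[t,\infty)$ with probability at least $1 - Ct^{A}$. Letting $t \to 0$ completes the proof.
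\end{proof}

\begin{proof}[Proof of Theorem \ref{thm 2}]
Let $\theta$ be any $(n,\epsilon)$-approximation with $\theta(0) = 0$, and put $f(t) \triangleq \E\nrm{\theta(t)}_{-1/2}^{2}$ and $\mathfrak{c} \triangleq \fq + 3$. Taking expectations in \eqref{approx energy} gives
\begin{equation*}
f(t) + 2\int_{s}^{t}f \leq f(s) + \mathfrak{c} \quad \text{for } s \leq t \leq s+1.
\end{equation*}
For integers $i \geq 0$ this yields first $\int_{i}^{i+1}f \geq f(i+1) - \mathfrak{c}$ and then $3f(i+1) \leq f(i) + 3\mathfrak{c}$. Thus $f(i) \leq \frac32\mathfrak{c}$ and $\sup f \leq \frac52\mathfrak{c}$. With $L \triangleq 3\mathfrak{c}$, the event $\{\nrm{\theta(i)}_{-1/2}^{2} \leq L\}$ has probability at least $\frac12$.

We now define $\theta^{n}$, starting from zero, on successive intervals $[i,i+1]$. If $\nrm{\theta^{n}(i)}_{-1/2}^{2} \leq L$, then we use Proposition \ref{prop glue} with $\vartheta = 1$, shifted in time. Otherwise we use the Galerkin approximation. In either case $\theta^{n}(i+1) \in E_{n}$, and the result is an $(n,\epsilon_{n})$-approximation. By \eqref{stopping} and \eqref{glue b}, there is $d > 0$, independent of $n$ and $i$, such that $\E[\cD_{n}(i+1) - \cD_{n}(i)] \geq d - \epsilon_{n}$. Therefore
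\begin{equation}\label{mean dissipation}
2\,\E\int_{0}^{n+1}\nrm{\theta^{n}}_{\iota}^{2}\,dt \leq (n+1)(\fq - d + \epsilon_{n}).
\end{equation}

Let $\mathfrak{u}$ be uniform on $[0,n]$ and independent of $W$. We apply Proposition \ref{prop compact} to $\tilde{\theta}^{n} \triangleq \theta^{n}(\mathfrak{u} + \cdot)$, driven by $W(\mathfrak{u}+\cdot) - W(\mathfrak{u})$. A further shift by $h$ changes the joint law by at most $2h/n$ in total variation. Hence the limit $\theta^{2}$ is stationary. By Fubini's theorem, for a.e.\ fixed $s$ the inequality in (M3) holds a.s.; by stationarity it then holds for $s = 0$. By \eqref{mean dissipation} and Fatou's lemma, $2\,\E\nrm{\theta^{2}(0)}_{\iota}^{2} \leq \fq - d$.

We obtain $\theta^{1}$ in the same way from the Galerkin approximations alone. For them $\cD_{n} \equiv 0$ and $f$ is bounded, so that $2\,\E\int_{0}^{1}\nrm{\tilde{\theta}^{n}}_{\iota}^{2}\,dt \to \fq$. Since $\langle N(\theta^{n},\theta^{n}),\theta^{n}\rangle = 0$ and $G \in L_{2}(U,L^{2})$, It\^o's formula also gives $\sup_{n,t}\E\nrm{\theta^{n}(t)}_{L^{2}}^{4} < \infty$. Because $-\frac12 < \iota < 0$, interpolation and uniform integrability allow us to pass to the limit. Thus $2\,\E\nrm{\theta^{1}(0)}_{\iota}^{2} = \fq$.
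\end{proof}

\subsection{Proof of Proposition \ref{prop base}}
In this subsection, constants may depend on $L$, $G$, and $\kappa$, but not on $n$, $\bt(0)$, or $T_{0}$. We decrease $T_{0}$ finitely many times.

\subsubsection{The stopping time}
Let $p'$ be the exponent conjugate to $p$. The map $F: L^{p} \to L^{p'}$ is bounded by $1$, and its derivative is bounded by $2p$. By Bernstein's inequality,
\begin{equation}\label{Phi bounds}
\nrm{\Phi_{t}(f)}_{L^{1}} \lesssim 1, \qquad \nrm{\Phi_{t}(f)}_{H^{2}} \lesssim t^{-15B}, \qquad \nrm{Y_{t}(f)}_{L^{p}} \lesssim t^{-15B}\nrm{f}_{-1}.
\end{equation}
Furthermore, $S_{t}: L^{p'} \to L^{2}$ has norm $O(t^{-5B})$, and $t\partial_{t}S_{t}$ obeys the same bounds as $S_{t}$. As $A \geq 20B + 1$, it follows that
\begin{equation}\label{Phi Lip}
(t,f) \mapsto t^{A}\Phi_{t}(f) \in L^{2} \text{ is Lipschitz on bounded subsets of } (0,1]\times\dot{H}^{-1}.
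\end{equation}

For each dyadic $T \leq \frac12$ we put $K \triangleq T^{-B}$, define $J$ by $2^{J} = K^{4}$, and set
\begin{equation*}
b_{j} \triangleq \min\{4^{j},\ K^{3}2^{-j}\}, \qquad \mathfrak{b}_{T} \triangleq \sum_{j\leq J}b_{j}\Delta_{j}^{2}, \qquad X_{T} \triangleq \langle\mathfrak{b}_{T}\bt,\bt\rangle.
\end{equation*}
The symbol of $\mathfrak{b}_{T}$ is $\lesssim \min\{\lvert k\rvert^{2}, K^{2}\}$ everywhere, and it is $\gtrsim \lvert k\rvert^{2}$ for $\lvert k\rvert \leq K$. By the second condition in \eqref{noise},
\begin{equation}\label{G bound}
\nrm{G^{*}\mathfrak{b}_{T}\bt}_{U}^{2} \lesssim \nrm{\mathfrak{b}_{T}\bt}_{-1}^{2} \lesssim X_{T}.
\end{equation}
Let $m \triangleq (1 + \nrm{\bt}_{L^{2}}^{2})^{\frac12}$, and let $T(s)$ be the dyadic number with $s \in [T(s), 2T(s))$. We define the local martingales
\begin{equation*}
M_{1} \triangleq 2\int_{0}^{\cdot}(\bt, dZ), \qquad M_{2} \triangleq \int_{0}^{\cdot}\frac{\langle\bt, dZ\rangle}{m}, \qquad M_{3} \triangleq 2\int_{0}^{\cdot}\frac{\langle\mathfrak{b}_{T(s)}\bt, dZ\rangle}{1 + X_{T(s)}}.
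\end{equation*}
Let $H(t)$ be the $C^{1/4}([0,t];L^{2})$-seminorm of $GW$, which is continuous in $t$. We set
\begin{equation*}
\ft \triangleq T_{0}\wedge\inf\{t: \lvert M_{1}(t)\rvert + \lvert M_{2}(t)\rvert + \lvert M_{3}(t)\rvert + H(t) \geq 1\}.
\end{equation*}
For $t \leq \ft$, the defect of $\bt$ equals $\int_{0}^{t}\Pi\,ds \geq e(t) - 1$. This gives the last bound in \eqref{key}. Hence, with \eqref{G bound}, the quadratic variations of $M_{1}, M_{2}, M_{3}$ have bounded densities up to $\ft$. By Brownian scaling, $\E H(t)^{4A} \lesssim t^{A}$. The Burkholder--Davis--Gundy (BDG) and Markov inequalities now give \eqref{stopping}.

It\^o's formula, $\langle N(\bt,\bt),\bt\rangle = 0$, $\nu \geq 0$, and \eqref{Phi bounds} give $dm \leq C\,dt + dM_{2}$. Therefore
\begin{equation}\label{monotone}
m(t) \leq m(s) + C \quad \text{for all } s \leq t \leq \ft.
\end{equation}

\subsubsection{The noise forces a large strain}

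\begin{lemma}\label{lem strain}
Let $T$ be dyadic with $2T \leq \ft$ and $K = T^{-B} \leq n$. Suppose that $m \leq 2/T$ and $e \leq T^{A-1}$ on $[T,2T]$. If $T_{0}$ is sufficiently small, then $\Sigma(s) \triangleq 1 + \nrm{Y_{s}(\bt(s))}_{L^{p}}$ satisfies
\begin{equation*}
\int_{T}^{2T}\Sigma\,ds > \frac{2}{T}.
\end{equation*}
\end{lemma}

\begin{proof}
We work on $[T,2T]$ and write $X = X_{T}$ and $\mathfrak{b} = \mathfrak{b}_{T}$. For small $T$, the operator $S_{s}$ is the identity on frequencies up to $16K^{4}$. Hence $\Delta_{j}\bt = \Delta_{j}\Lambda^{-3}D\cdot Y_{s}(\bt)$ for $j \leq J+3$. Let $u_{j} \triangleq \Delta_{j}\nabla^{\bot}\Lambda^{-1}\bt$. Bernstein's inequality and $8/p \leq \kappa$ give
\begin{equation}\label{strain controls}
1 + X \lesssim \Sigma^{2}, \qquad 2^{j}\nrm{\Delta_{j}\bt}_{L^{\infty}} + \nrm{\nabla u_{j}}_{L^{\infty}} \lesssim K^{\kappa}\Sigma \quad \text{for } j \leq J+3.
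\end{equation}
Since $m \leq 2/T$ and $B \geq 2$, we also have
\begin{equation}\label{tail}
\tilde{X} \triangleq \sum_{j\geq0}b_{j}\nrm{\Delta_{j}\bt}_{L^{2}}^{2} \lesssim X + K^{-1}m^{2} \lesssim 1 + X.
\end{equation}

We claim that
\begin{equation}\label{flux}
\lvert\langle N(\bt,\bt), \mathfrak{b}\bt\rangle\rvert \lesssim J^{2}K^{\kappa}\Sigma\,(1+X).
\end{equation}
To prove this, we fix $j \leq J$, put $\varphi \triangleq \Delta_{j}^{2}\bt$, and split the velocity at the block $j+3$.

First, let $\underline{u} \triangleq \sum_{k\leq j+3}u_{k}$ and $\underline{\theta} \triangleq \sum_{i\leq j+5}\Delta_{i}\bt$. By the frequency supports and $\nabla\cdot\underline{u} = 0$,
\begin{equation*}
\lvert\langle\underline{u}\cdot\nabla\bt, \varphi\rangle\rvert = \lvert\langle[\Delta_{j}, \underline{u}\cdot\nabla]\underline{\theta}, \Delta_{j}\bt\rangle\rvert \lesssim 2^{-j}\nrm{\nabla\underline{u}}_{L^{\infty}}\nrm{\underline{\theta}}_{1}\nrm{\Delta_{j}\bt}_{L^{2}}.
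\end{equation*}
The sequence $4^{-i}b_{i}$ is non-increasing and consecutive weights are comparable. Hence $4^{-j}b_{j}\nrm{\underline{\theta}}_{1}^{2} \lesssim \tilde{X}$. After multiplication by $b_{j}$, this part is therefore $\lesssim JK^{\kappa}\Sigma\tilde{X}$.

Next, let $k \geq j+4$ and $\theta_{(k)} \triangleq \sum_{\lvert i-k\rvert\leq2}\Delta_{i}\bt$. Then $u_{k} = \mathcal{K}_{k}\ast\theta_{(k)}$ for an odd kernel on $\mathbb{R}^{2}$ with $\int\lvert h\rvert\lvert\mathcal{K}_{k}(h)\rvert\,dh \lesssim 2^{-k}$. By the frequency supports and symmetrization,
\begin{align*}
\langle u_{k}\cdot\nabla\bt,\varphi\rangle &= -\langle\theta_{(k)}u_{k}, \nabla\varphi\rangle\\
&= -\frac12\int_{\mathbb{R}^{2}}\int_{\T^{2}}\mathcal{K}_{k}(h)\cdot[\nabla\varphi(x) - \nabla\varphi(x-h)]\,\theta_{(k)}(x)\theta_{(k)}(x-h)\,dx\,dh.
\end{align*}
This is $\lesssim 4^{j}\nrm{\Delta_{j}\bt}_{L^{\infty}}2^{-k}\nrm{\theta_{(k)}}_{L^{2}}^{2}$. The sequence $2^{i}b_{i}$ is non-decreasing. Hence the sum over $k$, multiplied by $b_{j}$, is $\lesssim K^{\kappa}\Sigma\tilde{X}$. Summing over $j \leq J$ and using \eqref{tail} proves \eqref{flux}.

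The other drift terms in \eqref{system a} are harmless. Indeed, $K^{4\gamma} \leq T^{-1}$ and $\nu K^{4} \lesssim T^{A-1-4B} \leq 1$, so that \eqref{Phi bounds} gives
\begin{equation*}
\lvert\langle\Lambda^{\gamma}\bt + \nu\Lambda\bt + s^{A}D\cdot\Phi_{s}(\bt), \mathfrak{b}\bt\rangle\rvert \lesssim T^{-1}X + T^{A-15B}K\sqrt{X} \lesssim T^{-1}(1+X).
\end{equation*}
The It\^o correction in $dX$ is $I \triangleq \nrm{\mathfrak{b}^{1/2}P_{n}G}_{L_{2}(U,L^{2})}^{2}$. It satisfies $I \gtrsim K^{2\kappa}$ by \eqref{noise} and $K \leq n$. It\^o's formula and \eqref{G bound} now yield
\begin{equation*}
d\log(1+X) \geq \Big[\frac{I}{1+X} - CJ^{2}K^{\kappa}\Sigma - \frac{C}{T}\Big]ds + dM_{3}.
\end{equation*}
We integrate over $[T,2T]$ and use $0 \leq X \lesssim K^{2}T^{-2}$, $\lvert M_{3}\rvert \leq 1$, and \eqref{strain controls}. This gives
\begin{equation}\label{Ito conclusion}
K^{2\kappa}\int_{T}^{2T}\Sigma^{-2}\,ds \lesssim J + J^{2}K^{\kappa}\int_{T}^{2T}\Sigma\,ds.
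\end{equation}
By H\"older's inequality, $T^{3} \leq (\int_{T}^{2T}\Sigma\,ds)^{2}\int_{T}^{2T}\Sigma^{-2}\,ds$. Thus, if $\int_{T}^{2T}\Sigma\,ds \leq 2/T$, then \eqref{Ito conclusion} implies $K^{\kappa}T^{6} \lesssim J^{2}$. But $K^{\kappa} \geq T^{-7}$ and $J \lesssim \log\frac1T$, so this is impossible for small $T$.
\end{proof}

\subsubsection{Lower bound on the reservoir}
Let $t \leq \ft$, and let $T$ be dyadic with $2T \leq t < 4T$. If $e(s) > T^{A-1}$ for some $s \in [T,2T]$, then $e(t) \geq \frac14T^{A-1}$ by \eqref{reservoir}. Otherwise, we claim that
\begin{equation}\label{gain}
\int_{T/2}^{2T}(\Pi + \pi_{n})\,ds \gtrsim T^{A-1}.
\end{equation}
There are three cases.
\begin{enumerate}
\item If $T^{-B} > n$, then $\pi_{n}(s) = s^{A-2}$ on $[T,2T]$, which gives \eqref{gain}.
\item If $m(T) \geq 1/T$, then $\nrm{\bt}_{L^{2}} \geq 1/(2T)$ on $[T/2,T]$ by \eqref{monotone}. The first term in \eqref{production} gives \eqref{gain}, because $\nu \geq s^{A}$.
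\item In the remaining case, $m \leq 2/T$ on $[T,2T]$ by \eqref{monotone}, so that Lemma \ref{lem strain} applies. The second term in \eqref{production} gives $\int_{T}^{2T}\Pi\,ds \geq 2T^{A}(\frac{2}{T} - 2T)$.
\end{enumerate}
By \eqref{system c}, we conclude in all cases that $e(t) \geq ct^{A-1}$.

Moreover, by \eqref{system b}, \eqref{Phi bounds}, and the choice of $\eta$,
\begin{equation*}
\nrm{\bR}_{L^{1}} \leq \nu\nrm{\bt}_{-1} + Ct^{A} \leq \frac{e}{200} + C't^{A} \leq \frac{e}{100}
\end{equation*}
for small $T_{0}$. This completes the proof of \eqref{key}.

\subsubsection{Regularity of the background}
By \eqref{system c} and \eqref{production}, $(te)' \geq 2\eta\nrm{\bt}_{L^{2}}^{2}\,te$. Hence \eqref{key} gives
\begin{equation*}
2\eta\int_{t/2}^{t}\nrm{\bt}_{L^{2}}^{2}\,ds \leq \log\frac{2e(t)}{e(t/2)} \lesssim \log\frac1t.
\end{equation*}
Together with \eqref{monotone}, this shows that $m(t) \leq 1/t$ for small $T_{0}$. With \eqref{Phi bounds} and \eqref{reservoir}, it follows that $\nrm{\bR}_{H^{1}} \lesssim t^{-1}$ and $\Pi + \lvert e'\rvert \lesssim t^{-2}$.

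By \eqref{N1} and \eqref{key}, the drift in \eqref{system a} is bounded in $\dot{H}^{-4}$. Therefore $\nrm{\bt(t) - \bt(s)}_{-4} \lesssim (t-s)^{1/4}$, and interpolation with $L^{2}$ yields
\begin{equation*}
\nrm{\bt(t) - \bt(s)}_{-1} \lesssim s^{-1}(t-s)^{\frac{1}{16}}.
\end{equation*}
By \eqref{system b} and \eqref{Phi Lip}, also $\nrm{\bR(t) - \bR(s)}_{L^{2}} \lesssim s^{-2}(t-s)^{1/16}$. Decreasing $T_{0}$ to absorb the constants gives \eqref{poly}. \qed

\subsection{Proof of Proposition \ref{prop CI}}
In this subsection all implicit constants are absolute. For $\lambda_{0} \in 5\mathbb{N}$ sufficiently large, depending on $A$, we define
\begin{equation*}
\lambda_{q+1} \triangleq \lambda_{q}^{1000}, \qquad t_{q} \triangleq \lambda_{q}^{-1/A},
\end{equation*}
so that $4t_{q+1} \leq t_{q}$. We take $T_{*} \leq t_{0}$. We write $[f]_{V}$ for the H\"older seminorm of order $\frac{1}{16}$ of a $V$-valued function of time.

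For $q \geq 1$ we construct $(y_{q}, R_{q})$, with $y_{q}$ of class $C^{1}$ in time, that solves
\begin{equation}\label{relaxed}
\partial_{t}y_{q} + \Lambda^{\gamma}y_{q} + 2N(\bt, y_{q}) + N(y_{q}, y_{q}) = D\cdot(R_{q} - \bR).
\end{equation}
Its energy gap is $\rho_{q} \triangleq e - \nrm{y_{q}}_{-1/2}^{2} - 2(\bt, y_{q}) + 2\cI[y_{q}]$.

\begin{hypothesis}\label{hyp}\rm
On $(0,\tau]$ the following hold.
\begin{enumerate}[(a)]
\item $P_{2\lambda_{q}}y_{q} = y_{q}$, and $(y_{q}, R_{q}, \rho_{q}) = (0, \bR, e)$ for $t \leq t_{q-1}$.
\item $\nrm{R_{q}}_{L^{1}} \leq (\frac{1}{25} - \frac{4}{\lambda_{q}})\rho_{q}$ and $\rho_{q} \leq 2e$. Moreover, $\rho_{q} \geq \lambda_{q}^{-1}$ for $t \geq t_{q}$, and $\rho_{q} \leq 2\lambda_{q-1}^{-2}$ for $t \geq 2t_{q-1}$.
\item $\sup_{t}(\nrm{y_{q}}_{L^{2}} + \nrm{R_{q} - \bR}_{H^{1}}) + [y_{q}]_{L^{2}} + [R_{q} - \bR]_{L^{2}} + [\rho_{q} - e]_{\mathbb{R}} \leq \lambda_{q}$.
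\end{enumerate}
\end{hypothesis}

By \eqref{strict} and $\tau \leq t_{0}$, this holds at level $q = 1$ with $(y_{1}, R_{1}) \triangleq (0,\bR)$. We now assume it at level $q$ and put $\theta_{q} \triangleq \bt + y_{q}$. By (c) and \eqref{poly}, on the interval $[t_{q}/2,\tau]$,
\begin{equation}\label{level q}
\sup_{t}(\nrm{\theta_{q}}_{L^{2}} + \nrm{R_{q}}_{H^{1}} + \rho_{q}) + [\theta_{q}]_{\dot{H}^{-1}} + [R_{q}]_{L^{2}} + [\rho_{q}]_{\mathbb{R}} \lesssim \lambda_{q}.
\end{equation}
The bounds on $\theta_{q}$ hold for $\bt$ as well.

\subsubsection{The perturbation}
Let $l \triangleq \lambda_{q}^{-80}$ and $\delta \triangleq \lambda_{q}^{-2}$, and let $\varphi_{l}$ be a standard mollifier supported in $(0,l)$. For $t \geq t_{q}$ we define
\begin{equation*}
R_{l} \triangleq \varphi_{l}\ast_{t}P_{\lambda_{q}^{5}}R_{q}, \qquad \rho_{l} \triangleq \varphi_{l}\ast_{t}\rho_{q}.
\end{equation*}
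By \eqref{level q},
\begin{equation}\label{mollification}
\nrm{R_{q} - R_{l}}_{L^{2}} + \lvert\rho_{q} - \rho_{l}\rvert \lesssim \lambda_{q}^{-4}.
\end{equation}
With $g \triangleq (\delta^{2} + \lvert R_{l}\rvert^{2})^{\frac12}$, we set
\begin{equation*}
h(t) \triangleq \frac{\rho_{l} - \delta}{4} - 3\int_{\T^{2}}g\,dx, \qquad \bar{a}_{j} \triangleq \big(3g + h + \ell_{j}(R_{l})\big)^{\frac12}.
\end{equation*}
By (b) and \eqref{mollification}, $h \geq (\frac14 - \frac{3}{25})\rho_{q} - 4\delta \geq 0$. Hence $\bar{a}_{j}^{2} \geq \delta/2$ by Lemma \ref{lem geo}.

Let $\chi(t) \in [0,1]$ be a fixed smooth function of $t/t_{q}$ that vanishes for $t \leq t_{q}$ and equals $1$ for $t \geq 2t_{q}$. The amplitudes $a_{j} \triangleq \chi\bar{a}_{j}$ satisfy
\begin{equation}\label{amplitudes}
\frac14\sum_{j}a_{j}^{2}\sigma_{j} = \chi^{2}R_{l}, \qquad \sum_{j}\nrm{a_{j}}_{L^{2}}^{2} = \chi^{2}(\rho_{l} - \delta).
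\end{equation}

The space-time derivatives of order $i \leq 5$ of $R_{l}$ and $\rho_{l}$ are $O(\lambda_{q}^{6+80i})$ in $L^{\infty}$. By the chain rule, those of $\bar{a}_{j}^{2}$ are $O(\delta\lambda_{q}^{88i})$ for $i \geq 1$, and those of $\bar{a}_{j}$ are $O(\lambda_{q}^{88i})$. Also $\bar{a}_{j} \lesssim \lambda_{q}^{3}$ and $t_{q}^{-1} \leq \lambda_{q}$. Consequently,
\begin{equation}\label{M}
\sum_{i=0}^{2}\nrm{\partial_{t}^{i}a}_{\cA^{1}} \lesssim \lambda_{q}^{440}.
\end{equation}
We define $w_{q+1} \triangleq w[a]$ by Lemma \ref{lem wave} with $\lambda = \lambda_{q+1}$, and set $y_{q+1} \triangleq y_{q} + w_{q+1}$. Then
\begin{equation}\label{w bounds}
\sum_{i=0}^{2}\nrm{\partial_{t}^{i}w_{q+1}}_{\cA^{0}} \lesssim \lambda_{q}^{940}, \qquad \sum_{i=0}^{2}\nrm{\partial_{t}^{i}\Lambda^{-1}w_{q+1}}_{\cA^{0}} \lesssim \lambda_{q}^{-60}.
\end{equation}

\subsubsection{Bounds on the new stress}
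By \eqref{wave stress} and \eqref{amplitudes}, the equation \eqref{relaxed} holds at level $q+1$ with
\begin{equation*}
R_{q+1} \triangleq R_{q} - \chi^{2}R_{l} + R_{O} + R_{L} + R_{N}.
\end{equation*}
Here the oscillation, linear, and Nash errors are
\begin{equation*}
R_{O} \triangleq Q(a,a), \qquad R_{L} \triangleq \cB(\partial_{t} + \Lambda^{\gamma})w_{q+1}, \qquad R_{N} \triangleq 2\cB N(w_{q+1}, \theta_{q}).
\end{equation*}
All three vanish for $t \leq t_{q}$. We bound $R_{O}$ by Lemma \ref{lem wave} and \eqref{M}, $R_{L}$ by \eqref{w bounds} and $\gamma \leq 1$, and $R_{N}$ by \eqref{N2}--\eqref{N3}, \eqref{level q}, and \eqref{w bounds}:
\begin{align*}
\nrm{R_{O}}_{L^{2}} &\lesssim \lambda_{q}^{-120}, & \nrm{R_{O}}_{H^{1}} + [R_{O}]_{L^{2}} &\lesssim \lambda_{q}^{880},\\
\nrm{R_{L}}_{L^{2}} &\lesssim \lambda_{q}^{-60}, & \nrm{R_{L}}_{H^{1}} + [R_{L}]_{L^{2}} &\lesssim \lambda_{q}^{940},\\
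\nrm{R_{N}}_{L^{2}} &\lesssim \lambda_{q}^{-59}, & \nrm{R_{N}}_{H^{1}} + [R_{N}]_{L^{2}} &\lesssim \lambda_{q}^{941}.
\end{align*}
Moreover, $\nrm{\chi^{2}R_{l}}_{H^{1}} + [\chi^{2}R_{l}]_{L^{2}} \lesssim \lambda_{q}^{2}$. With \eqref{mollification} we obtain, for large $\lambda_{0}$,
\begin{equation}\label{new stress}
\nrm{R_{q+1} - (1-\chi^{2})R_{q}}_{L^{1}} \leq \lambda_{q}^{-1}\delta.
\end{equation}

\subsubsection{Bounds on the new energy gap}
The frequency supports of $y_{q}$ and $w_{q+1}$ are disjoint, so that
\begin{equation*}
\rho_{q+1} = \rho_{q} - \nrm{w_{q+1}}_{-1/2}^{2} - 2(\bt, w_{q+1}) + 2\cI[w_{q+1}].
\end{equation*}
By \eqref{level q}, \eqref{w bounds}, $\nrm{Z}_{L^{2}} \leq 1$, and $\lambda_{q+1}^{\gamma} \leq \lambda_{q}$,
\begin{equation}\label{cross}
\lvert(\bt, w_{q+1})\rvert + \lvert(\Lambda^{\gamma}\bt, w_{q+1})\rvert + \lvert\cI[w_{q+1}]\rvert \lesssim \lambda_{q}^{-58}1_{\{t\geq t_{q}\}}.
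\end{equation}
We estimate time increments with the same bounds and $\lvert(f, w_{q+1})\rvert \leq \nrm{f}_{-1}\nrm{w_{q+1}}_{L^{2}}$. This gives $[\rho_{q+1} - \rho_{q}]_{\mathbb{R}} \lesssim \lambda_{q}^{941}$. Thus every quantity in (c) increases by $O(\lambda_{q}^{941})$, and (c) holds at level $q+1$. The hypothesis (a) at level $q+1$ is clear.

We turn to (b). For $t \leq t_{q}$ it follows from (a) and \eqref{strict}. For $t \geq t_{q}$, let $\rho^{\flat} \triangleq (1-\chi^{2})\rho_{q} + \chi^{2}\delta$, so that $\delta \leq \rho^{\flat} \leq \rho_{q}$. By \eqref{wave energy}, \eqref{mollification}, \eqref{amplitudes}, and \eqref{cross},
\begin{equation}\label{new gap}
\lvert\rho_{q+1} - \rho^{\flat}\rvert \leq \lambda_{q}^{-1}\delta, \qquad \nrm{w_{q+1}}_{-1/2}^{2} \leq 2\rho_{q}.
\end{equation}
Together with \eqref{new stress}, this yields
\begin{equation*}
\nrm{R_{q+1}}_{L^{1}} \leq \Big(\frac{1}{25} - \frac{3}{\lambda_{q}}\Big)\rho^{\flat} \leq \frac{\frac{1}{25} - \frac{3}{\lambda_{q}}}{1 - \frac{1}{\lambda_{q}}}\,\rho_{q+1} \leq \Big(\frac{1}{25} - \frac{4}{\lambda_{q+1}}\Big)\rho_{q+1}.
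\end{equation*}
Also $\rho_{q+1} \geq \delta/2 \geq \lambda_{q+1}^{-1}$. For $t \geq 2t_{q}$ we have $\rho_{q+1} \leq 2\delta \leq e$. For $t \in [t_{q}, 2t_{q}]$ we have $\rho_{q} = e$ by (a), and hence $\rho_{q+1} \leq 2e$. This closes the induction.

\subsubsection{Concluding the proof of Proposition \ref{prop CI}}
Fix $t \in (0,\tau]$. Only indices $q$ with $t_{q} \leq t$ have $w_{q+1}(t) \neq 0$, and at most two of these satisfy $t \leq 2t_{q-1}$. By (b) and \eqref{new gap},
\begin{equation}\label{two cases}
\nrm{w_{q+1}(t)}_{-1/2}^{2} \leq 2\rho_{q}(t) \leq
\begin{cases}
4e(t) & \text{if } t \leq 2t_{q-1},\\
4\lambda_{q-1}^{-2} & \text{if } t > 2t_{q-1}.
\end{cases}
\end{equation}
The $w_{q}$ are mutually orthogonal, and $e$ is continuous with $e(0) = 0$. Hence $y_{q}$ converges in $C([0,\tau];\dot{H}^{-1/2})$ to some $w$ with $w(0) = 0$. For the same reason $\rho_{q} \to 0$ and $\nrm{R_{q}}_{L^{1}} \to 0$ uniformly in time. Furthermore, $P_{n}w = P_{n}y_{q}$ for large $q$.

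Passing to the limit with \eqref{N1} gives \eqref{CI a} and the identity in \eqref{CI b}. The bound in \eqref{CI b} follows from \eqref{cross}, because $t_{q} \leq t$ means $\lambda_{q}^{-1} \leq t^{A}$.

Next, $10^{6}A\gamma \leq \frac12$ implies $\lambda_{q+1}^{\gamma} = t_{q-1}^{-10^{6}A\gamma} \leq t_{q-1}^{-1/2} \leq \lambda_{q-1}$. Therefore, by \eqref{two cases} and \eqref{strict},
\begin{equation*}
\nrm{w(t)}_{\iota}^{2} \lesssim \sum_{q}\lambda_{q+1}^{\gamma}\nrm{w_{q+1}(t)}_{-1/2}^{2} \lesssim t^{-\frac12}e(t) + \sum_{q:\,t_{q-1}\leq t}\lambda_{q-1}^{-1} \lesssim t^{-\frac12}e(t).
\end{equation*}
By \eqref{cross}, also $\lvert(\Lambda^{\gamma}\bt, w)\rvert \lesssim t^{A} \leq e$. Thus \eqref{CI c} holds if $T_{*}$ is sufficiently small.

Finally, every step of the construction is given by explicit formulas that involve only the past of the data and do not involve $\tau$. This proves the last assertion. \qed

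\section{Appendix}

\subsection{Proof of Proposition \ref{prop compact}}
We follow the compactness method of \cite{FG95}. By \eqref{approx energy},
\begin{equation*}
\nrm{\theta^{n}(t)}_{-1/2}^{2} + 2\int_{0}^{t}\nrm{\theta^{n}}_{\iota}^{2}\,ds \leq \nrm{\theta^{n}(0)}_{-1/2}^{2} + (\fq+1)t + 2 + 2\int_{0}^{t}(P_{n}\theta^{n}, G\,dW^{n}).
\end{equation*}
The last term has quadratic variation at most $4\fq\int_{0}^{t}\nrm{\theta^{n}}_{\iota}^{2}\,ds$. Localization, the BDG inequality, and Young's inequality give \eqref{moment}. In particular, $\theta^{n} - P_{n}\theta^{n} \to 0$ in $L^{2}(\Omega\times(0,T);\dot{H}^{-1/2})$.

By the projected equation and \eqref{N1}, $P_{n}\theta^{n}$ is bounded in probability in
\begin{equation*}
L^{\infty}(0,T;\dot{H}^{-1/2})\cap L^{2}(0,T;\dot{H}^{\iota})\cap C^{1/4}([0,T];\dot{H}^{-4}).
\end{equation*}
Since $\iota > -\frac12$, this space embeds compactly in $C([0,T];\dot{H}^{-4})\cap L^{2}(0,T;\dot{H}^{-1/2})$, by the Arzel\`a--Ascoli theorem and interpolation. As usual, we regard $W^{n}$ as a continuous process in a Hilbert space into which $U$ has a Hilbert--Schmidt embedding. By the theorems of Prokhorov and Skorokhod, we may pass to a subsequence and change the probability space so that $(\theta^{n}, P_{n}\theta^{n}, W^{n}) \to (\theta,\theta,W)$ a.s.

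The increments of $W^{n}$ after time $t$ are independent of $(P_{n}\theta^{n}, W^{n})|_{[0,t]}$, and this property passes to the limit. Hence $W$ is a Wiener process for the filtration generated by $(\theta,W)$. Now (M1) follows from \eqref{moment} and Fatou's lemma, and (M2) follows from \eqref{N1}.

The stochastic integrals converge in probability, locally uniformly in time. To see this, we replace the integrand by the adapted step process $P_{k}\theta^{n}(\lfloor t/h\rfloor h)$. The resulting integrals are finite sums and converge locally uniformly. The quadratic variation of the error tends to zero as $n \to \infty$, $h \to 0$, and $k \to \infty$, in this order. Along a further subsequence, the stochastic integrals therefore converge locally uniformly a.s.

For a.e.\ $\omega$ there is a subsequence along which $\theta^{n}(s) \to \theta(s)$ in $\dot{H}^{-1/2}$ for a.e.\ $s$. For every $t \geq s$,
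\begin{equation*}
\nrm{\theta(t)}_{-1/2}^{2} + 2\int_{s}^{t}\nrm{\theta}_{\iota}^{2} \leq \liminf_{n\to\infty}\Big[\nrm{P_{n}\theta^{n}(t)}_{-1/2}^{2} + 2\int_{s}^{t}\nrm{\theta^{n}}_{\iota}^{2}\Big].
\end{equation*}
Hence \eqref{approx energy} gives (M3) for a.e.\ $s$.

If $\theta^{n}(0) = P_{n}\theta^{\mathrm{in}}$, then the initial energies converge as well, so that $\cD(t) \geq \limsup_{n}\cD_{n}(t)$ for every $t$. This gives (M3) for $s = 0$. It also gives \eqref{defect limit}, by Fatou's lemma for events. \qed

\end{document}
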